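\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\def\mr{{\mathbb R}}
\def\mh{{\mathbb H}}
\def\ms{{\mathbb S}}
\def\mcl{{\mathcal L}}
\def\mcu{{\mathcal U}}
\def\intx{\mathring{X}}
\def\p{\partial}
\def\eps{\varepsilon}
\def\ka{\kappa}
\def\La{\Lambda}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Boundary Estimates on Poincar\'e--Einstein Manifolds]{Sojourn Times and Boundary Estimates on Poincar\'e--Einstein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We use the sojourn time of geodesics to prove that the conformal infinity of a Poincar\'e--Einstein manifold of dimension at least four controls the metric on a collar of definite size, with no assumption on the interior. We also prove that a complete Einstein manifold with Euclidean space at infinity is hyperbolic, and a compactness theorem for fillings of arbitrary topology.
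\end{abstract}
\maketitle

\section{Introduction}

Poincar\'e--Einstein manifolds are Einstein manifolds modeled near infinity on
\begin{equation*}
\mh^{n+1}=\{(x,y): x>0,\ y\in\mr^n\},\qquad g=\frac{dx^2+dy^2}{x^2}.
\end{equation*}
More precisely, let $X$ be a compact connected manifold of dimension $n+1$ with boundary $M$. One asks that the metric $g$ on the interior $\intx$ satisfy $\Ric(g)=-ng$, and that $\varrho^2g$ extend to a $C^2$ metric on $X$ for a boundary defining function $\varrho$. The conformal class induced on $M$, which we assume to be smooth, is the conformal infinity, and $g$ is called a filling of it. Throughout the paper $n\geq3$. By \cite{CDLS,FG}, each smooth metric $h_0$ in the conformal infinity determines a collar of $M$ on which
\begin{equation}\label{prod}
g=\frac{dx^2+h(x)}{x^2},\qquad h(x)=h_0-x^2P+\dots+x^nh_n+\cdots,
\end{equation}
where $P$ is the Schouten tensor of $h_0$. The terms that precede $x^nh_n$, including a multiple of $x^n\log x$ if $n$ is even, are local functions of $h_0$. The trace-free part of $h_n$ depends on the whole filling, and so does the width of the collar. We address the question of whether $h_0$ nevertheless bounds them, that is, whether fillings can degenerate at the boundary while their conformal infinities converge.

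This question arises in the existence problem. Graham and Lee \cite{GL} filled the conformal classes near the round sphere, and a continuity or degree argument that goes further, as in Anderson's program \cite{An3} in dimension four, has to exclude such a degeneration. Compactness theorems were proved by Chang and Ge \cite{CG1}, Chang, Ge and Qing \cite{CGQ}, and Chang, Ge, Jin and Qing \cite{CGJQ}. They concern boundaries of positive Yamabe type, and use further hypotheses, such as restrictions on the topology, non-concentration of $h_n$, integral smallness of the Weyl tensor, or a Yamabe invariant close to that of the sphere.

A degeneration at the boundary leads, after rescaling, to an Einstein metric with flat $\mr^n$ at infinity, and so to the question of whether such a metric must be hyperbolic. Under additional global hypotheses this was proved by Lee and Wang \cite{LW}, by Chang and Ge \cite{CG2} in dimension four, where it yields a further compactness theorem, and by Ge and Chang \cite{GC} in higher dimensions. Rigidity for the round sphere was proved in \cite{Q,DJ,LQS}. Chang, Yang and Zhang \cite{CYZ} showed that a non-positively curved filling of $\ms^1\times\ms^{n-1}$ is hyperbolic.

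We answer both questions without additional hypotheses. Since the results are local on $M$, we use the following setting. Let $(\intx,g)$ be any complete connected manifold of dimension $n+1$ with $\Ric(g)=-ng$. We say that a Riemannian $n$-manifold $(M,h_0)$, not necessarily compact or complete, \emph{lies at infinity} of $g$ if there are a neighborhood $\mcu=\{0\leq x<\delta(y)\}$ of $\{0\}\times M$ in $[0,\infty)\times M$ and an embedding $E:\mcu\cap\{x>0\}\to\intx$ such that
\begin{equation}\label{inf}
E^*g=\frac{dx^2+h(x)}{x^2},\qquad h(x)=h_0-x^2P+O(x^3).
\end{equation}
The remainder is required to stay $O(x^3)$, locally uniformly on $M$, under any number of the derivatives $x\p_x$ and $\p_y$. Nothing is assumed about the rest of $\intx$. By \cite{CDLS}, every Poincar\'e--Einstein manifold is of this type. The curves $t\mapsto E(e^t,y)$ are unit speed geodesics, so $E$ extends smoothly to $(0,\infty)\times M$. By the Gauss lemma $E^*g$ keeps its form there, although $h(x)$ may degenerate. We write $B_R$ for the ball of radius $R$ about $0$ in $\mr^n$.

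\begin{theorem}\label{main}
Let $m\geq3$ and $\La\geq1$. There exist $x_0>0$ and $C$, depending only on $n,m,\La$, with the following property. Suppose that $(M,h_0)$ lies at infinity of $g$ and contains a coordinate ball $B_2$ on which
\begin{equation}\label{data}
\La^{-1}I\leq h_0\leq\La I,\qquad \|h_0\|_{C^{m+5}(B_2)}\leq\La.
\end{equation}
Then $E$ is an embedding of $(0,x_0]\times B_1$, and
\begin{equation}\label{est}
\big\|(x\p_x)^j\big(h(x)-h_0+x^2P\big)\big\|_{C^m(B_1)}\leq Cx^3,\qquad 0<x\leq x_0,\quad j\leq3.
\end{equation}
In particular the curvature of $x^2g$ is bounded by $C$ there. If $m\geq n$, then also $\|h_n\|_{C^{m-n}(B_1)}\leq C$.
\end{theorem}

For instance, if a flat domain $\Omega\subset\mr^n$ lies at infinity of $g$, scaling gives $|h_n(p)|\leq C_n\operatorname{dist}(p,\p\Omega)^{-n}$. This is an analogue for Einstein metrics of the Kraus--Nehari bound on the Schwarzian derivative of a univalent function. The Liouville theorem is the following.

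\begin{theorem}\label{liouville}
Let $K\subset\ms^n$ be a compact set of finite Hausdorff measure in dimension $\frac{n(n-2)}{n+2}$. If a manifold conformal to $\ms^n\setminus K$ lies at infinity of $g$, then $(\intx,g)$ is isometric to $\mh^{n+1}$. This applies in particular to $\mr^n$ and to $\mr\times\ms^{n-1}$.
\end{theorem}

We do not know whether the dimension of $K$ can be raised.

\begin{cor}\label{unique}
Let $(X,g)$ be a Poincar\'e--Einstein manifold and let $M_0$ be a component of its boundary. Suppose that the universal cover of $M_0$ is conformal to $\ms^n\setminus K$, with $K$ as above, and that $\pi_1(M_0)\to\pi_1(X)$ is injective. Then $g$ has constant curvature $-1$.
\end{cor}

By Schoen and Yau \cite{SY}, a closed locally conformally flat manifold of positive scalar curvature has such a universal cover, with $\dim K\leq\frac{n-2}2$. The AdS--Schwarzschild fillings of $\ms^1\times\ms^{n-1}$ show that the condition on $\pi_1$ cannot be dropped.

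As an application of Theorem \ref{main}, we prove in Section \ref{compact} a compactness theorem in which the topology of the fillings is arbitrary.

\begin{theorem}\label{cpt}
Let $M$ be closed, let $h_0^{(j)}\to h_0$ in $C^\infty(M)$, and let $(X_j,g_j)$ be fillings of $(M,[h_0^{(j)}])$. There is $x_0>0$ such that the collars $(0,x_0]\times M$ are embedded in $X_j$ and, along a subsequence, $x^2g_j$ converges in $C^{2,\alpha}([0,x_0]\times M)$ for all $\alpha<1$.

If $h_0$ has positive scalar curvature, the complements of the collars have bounded diameter, and a subsequence converges in the pointed Gromov--Hausdorff sense to the union of the limiting collar and a compact set. Outside a compact set of Hausdorff dimension at most $n-3$, the limit is a smooth Einstein manifold and the convergence is smooth. If moreover $n=3$, the Weyl tensors are bounded in $L^2$ and the limit is an orbifold with finitely many singular points.
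\end{theorem}

Interior orbifold points do occur, see \cite{Bi}.

Our main tool comes from the work of S\'a Barreto and Wang \cite{SW} on the scattering relation, which builds on \cite{SWu,MSV}. Their idea is to subtract the logarithmic divergence from the time and divide the Hamiltonian by the defining function. The geodesic flow then crosses the boundary transversally in finite time, and this gives the asymptotics of the distance function $r$. Their theorems require non-trapping, but the mechanism is local, and we use it to control the sojourn time
\begin{equation}\label{soj}
b_z(p)=\lim_{x\to0}\big(r(z,E(x,p))+\log x\big),\qquad z\in\intx,\ p\in M.
\end{equation}
We show that the metric $4e^{-2b_z}h_0$ has scalar curvature at most $n(n-1)$, in a weak sense, and volume at most that of the unit sphere. When $z$ is close to $M$ this metric concentrates, and the sharp Sobolev inequality forces its volume to be almost maximal. Then $g$ is almost hyperbolic near $z$. The comparison of the Yamabe invariant with the volume ratio, and its use to pinch the curvature, are due to Dutta and Javaheri \cite{DJ} and Li, Qing and Shi \cite{LQS}. Their inequality involves the global Yamabe invariant of a closed boundary. Here it is replaced by a differential inequality, which can be localized. In Section \ref{collar} we pass from the curvature bound to \eqref{est} by an induction on scales.

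The argument can be followed explicitly in $\mh^{n+1}$. For $z=(x,y)$ one finds
\begin{equation*}
b_z(p)=\log\frac{x^2+|y-p|^2}{x},\qquad 4e^{-2b_z}h_0=\Big(\frac{2x}{x^2+|y-p|^2}\Big)^2dp^2.
\end{equation*}
This is the unit sphere in stereographic coordinates, concentrating at $y$ as $x\to0$. On the other hand, the metric
\begin{equation*}
\frac1{\varrho^2}\Big(\frac{d\varrho^2}{1-\varrho^n}+(1-\varrho^n)d\theta^2+dy^2\Big),\qquad 0<\varrho\leq1,\quad\theta\in\mr/\tfrac{4\pi}n\mathbb Z,\quad y\in\mr^{n-1},
\end{equation*}
is complete and Einstein, has the flat $\ms^1\times\mr^{n-1}$ at infinity, and has $h_n\neq0$. Its rescalings show that the ball in Theorem \ref{main} has to be embedded.

\section{The sojourn time, the conformal Laplacian and the volume ratio}\label{sojourn}

We begin with the geodesic flow near $M$. Let $\bar g=dx^2+h(x)$ and $D=x\p_x$, and let $\Delta=\operatorname{div}\operatorname{grad}$. Where $h(x)$ is positive definite, define the endomorphism
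\begin{equation*}
Z=\frac1{2x}h(x)^{-1}\p_xh(x),
\end{equation*}
which is self-adjoint for $h(x)$. Write covectors as $\xi\,dx/x+\eta\,dy$, so that unit covectors satisfy $\xi^2+x^2|\eta|^2=1$, with the norm of $h(x)$. As in \cite{SW}, we divide the Hamilton vector field by $x$. In the parameter $\tau$ given by $d\tau=x\,dt$, which is the arclength of $\bar g$, the equations are
\begin{equation}\label{flow}
\dot x=\xi,\quad\dot y=xh(x)^{-1}\eta,\quad\dot\xi=-x|\eta|^2+x^3\langle Z\eta,\eta\rangle,\quad\dot\eta=-\tfrac x2\p_y|\eta|^2.
\end{equation}
They are regular at $x=0$, where $\dot x=\pm1$, and they give $\frac d{d\tau}|\eta|^2=-2x\xi\langle Z\eta,\eta\rangle$.

In a region where $x^2|Z|\leq\frac12$ we have $\dot\xi\leq-\frac12x|\eta|^2$, so $x$ is concave in $\tau$. In such a region,
\begin{equation}\label{short}
\text{a geodesic arc contained in }\{x\leq\delta\}\text{ has $\bar g$-length at most }7\delta.
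\end{equation}
Indeed, where $|\xi|\geq\frac12$ we have $d\tau\leq2|dx|$, which contributes at most $4\delta$. Where $|\xi|\leq\frac12$ we have $-\dot\xi\geq\frac3{8\delta}$, which contributes at most $\frac83\delta$.

\begin{lemma}\label{dist}
Let $z\in\intx$ and $\beta(x,y)=r(z,E(x,y))+\log x$. The limit \eqref{soj} exists and is locally Lipschitz on $M$. Locally uniformly in $y$,
\begin{equation}\label{beta}
\beta(x,y)=b_z(y)+O(x^2).
\end{equation}
If $z=E(x,y)$, then $b_z(y)\leq\log x$.
\end{lemma}

\begin{proof}
Take coordinate balls $B\Subset B'\Subset M$. Choose $\delta$ so small that $Q=(0,\delta]\times\overline{B'}$ lies in $\mcu$, that $z\notin E(Q)$, that $x^2|Z|\leq\frac12$ on $Q$, and that the $\bar g$-distance in $Q$ from $(0,\delta]\times B$ to the lateral boundary exceeds $7\delta$.

Let $w\in(0,\delta)\times B$ be a point where $\beta$ is differentiable, and follow a minimizing geodesic from $E(w)$ to $z$. It has to leave $Q$, and by \eqref{short} it first reaches $x=\delta$. By concavity, $\xi\geq0$ up to that moment. At $x=\delta$ we have $|\eta|\leq1/\delta$, and along the arc $|d\log|\eta||\leq C\,dx$. Hence $|\eta|\leq C$ at $w$, with $C$ independent of $w$. At $w$,
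\begin{equation*}
d\beta=(1-\xi)\frac{dx}x-\eta\,dy,\qquad0\leq1-\xi\leq1-\xi^2=x^2|\eta|^2.
\end{equation*}
So $|\p_y\beta|\leq C$ and $0\leq\p_x\beta\leq Cx$ almost everywhere. Since $\beta$ is locally Lipschitz for $x>0$, the limit exists, is Lipschitz on $B$, and satisfies \eqref{beta}. By the triangle inequality $\beta$ is non-decreasing in $x\in(0,\infty)$, which gives the last statement.
\end{proof}

Let $V(\ell)$ be the volume of a ball of radius $\ell$ in $\mh^{n+1}$. By the Bishop--Gromov theorem, $\Vol B(z,\ell)/V(\ell)$ decreases from $1$ to a limit $\Theta(z)$, and $\Theta(z)=1$ only if $(\intx,g)$ is $\mh^{n+1}$. We use the notation
\begin{equation*}
s=\tfrac{n-2}2,\quad q=\tfrac{2n}{n-2},\quad c_n=\tfrac{n(n-2)}4,\quad\omega_n=\Vol(\ms^n),\quad Y=c_n\omega_n^{2/n}.
\end{equation*}
With $J=\tr_{h_0}P$, the conformal Laplacian of $h_0$ is $L=-\Delta_{h_0}+sJ$. On $\ms^n$ and on $\mr^n$ one has the sharp Sobolev inequality $\int\phi L\phi\geq Y\|\phi\|_q^2$. Both main theorems rest on the next result.

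\begin{prop}\label{key}
For each $z\in\intx$, the function $u=(2e^{-b_z})^s$ satisfies
\begin{gather}
Lu\leq c_nu^{q-1}\quad\text{in the sense of distributions on }M,\label{sub}\\
\int_Mu^q\,dv_{h_0}\leq\Theta(z)\,\omega_n.\label{mass}
\end{gather}
\end{prop}

\begin{proof}
Write $dv_g=x^{-n-1}a\,dx\,dv_{h_0}$. By \eqref{inf}, $a=1+O(x^2)$ and $D\log a=-Jx^2+O(x^3)$, and
\begin{equation*}
\Delta_g=D^2-nD+(D\log a)D+x^2\Delta_{h(x)}.
\end{equation*}
Let $r=r(z,\cdot)$. The Laplacian comparison theorem gives $\Delta_gr\leq n\coth r$ in the sense of distributions, and $|dr|=1$ almost everywhere. Hence
\begin{equation}\label{bulk}
\big(\Delta_g+s(n-s)\big)e^{-sr}\geq-sn(\coth r-1)e^{-sr}.
\end{equation}
Put $v=e^{-sb_z}$. By \eqref{beta}, $e^{-sr}=x^s(v+O(x^2))$ and $\coth r-1=2x^2(e^{-2b_z}+O(x^2))$.

We test \eqref{bulk} with $\Psi=x^s\chi(t)\psi(y)$, where $t=\log x$ and $0\leq\psi\in C_c^\infty(M)$. The function $\chi\geq0$ equals $1$ on $[-2\ell,-\ell]$, is supported in $[-2\ell-1,-\ell+1]$, and is bounded in $C^2$ as $\ell\to\infty$. Since $2s-n=-2$,
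\begin{equation*}
\big(\Delta_g+s(n-s)\big)\Psi=x^{s+2}\Big[(e^{-2t}\chi')'\psi-\chi L\psi+O(x\chi+|\chi'|)\Big].
\end{equation*}
Also $x^{s+2}e^{-sr}dv_g=(v+O(e^{2t}))\,dt\,dv_{h_0}$. The first term in the bracket integrates to zero against $v\,dt$, and its integral against the remainder $O(e^{2t})$ is bounded. So \eqref{bulk} becomes
\begin{equation*}
-\ell\int_MvL\psi\geq-2sn\ell\int_Me^{-2b_z}v\psi+O(1).
\end{equation*}
Divide by $\ell$ and let $\ell\to\infty$. Since $2sn\,e^{-2b_z}=c_nu^{q-2}$, this is \eqref{sub}.

Now fix a compact set $A\subset M$ and $\eps>0$. For small $\delta$, \eqref{beta} shows that $B(z,\ell)$ contains the image under $E$ of $\{y\in A,\ e^{b_z(y)+\eps-\ell}<x<\delta\}$, on which $E$ is injective and $a\geq1-\eps$. Thus
\begin{equation*}
\Vol B(z,\ell)\geq\frac{1-\eps}ne^{n(\ell-\eps)}\int_Ae^{-nb_z}dv_{h_0}-O(1).
\end{equation*}
As $V(\ell)\sim\omega_n2^{-n}e^{n\ell}/n$ and $u^q=2^ne^{-nb_z}$, we obtain \eqref{mass}.
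\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Both \eqref{sub} and \eqref{mass} are conformally invariant. So we may assume that they hold for a positive function $u$ on $\ms^n\setminus K$ with the round metric. Let $q'=\frac{2n}{n+2}$, so that $n-2q'=\frac{n(n-2)}{n+2}$. A compact set of finite Hausdorff measure in this dimension has zero $W^{2,q'}$ capacity. Hence there are $\chi_j\in C_c^\infty(\ms^n\setminus K)$ with $0\leq\chi_j\leq1$ and $\chi_j\to1$ in $W^{2,q'}(\ms^n)$, see \cite[Chapters 3 and 5]{AH}.

Let $0\leq\varphi\in C^\infty(\ms^n)$ and $\psi=L^{-1}\varphi$. Then $\psi\geq0$, and the Sobolev inequality gives $\|\psi\|_q\leq Y^{-1}\|\varphi\|_{q'}$. We test \eqref{sub} with $\chi_j\psi$. Since $u\in L^q$, we can pass to the limit and get
\begin{equation*}
\int u\varphi\leq c_n\int u^{q-1}\psi\leq c_nY^{-1}\|u\|_q^{q-1}\|\varphi\|_{q'}.
\end{equation*}
By duality $\|u\|_q^{q-2}\geq\omega_n^{2/n}$, that is, $\int u^q\geq\omega_n$. By \eqref{mass}, $\Theta(z)=1$.
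\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
By the injectivity assumption, each component of the preimage of a collar of $M_0$ in the universal cover of $\intx$ is a collar of the universal cover of $M_0$. So Theorem \ref{liouville} applies to the universal cover of $\intx$.
\end{proof}

Next we localize this argument. Let $W$ be the Weyl tensor of $g$. Since $g$ is Einstein, $W$ is the difference between its curvature tensor and that of constant curvature $-1$.

\begin{prop}\label{small}
Assume \eqref{data}. For all $\ka>0$ and $k\in\mathbb N$ there is $x_1=x_1(n,\La,\ka,k)>0$ such that, at every point $z=E(x,y)$ with $x\leq x_1$ and $|y|\leq\frac74$,
\begin{equation*}
\Theta(z)\geq1-\ka,\qquad|\nabla^jW|_g(z)\leq\ka,\quad j\leq k.
\end{equation*}
\end{prop}

\begin{proof}
Suppose that $\Theta(z)<1-\ka$. We bound $u(y)$ by the method of Brezis and Kato \cite{BK}, with constants depending only on $n,\La,\ka$. Choose $\eps>0$ with $(1-\eps)^2>(1-\ka)^{2/n}$. On a ball $B$ of definite radius about $y$, the matrix $h_0$ is so close to a constant one that
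\begin{equation*}
\int|d\phi|^2\geq(1-\eps)Y\|\phi\|_q^2,\qquad\phi\in H^1_0(B),
\end{equation*}
with all norms taken for $h_0$. Fix $\lambda\in(1,q/2)$ with $(2\lambda-1)/\lambda^2>1-\eps$. Let $f=u^\lambda$, and let $\chi\in C_c^\infty(B)$ equal $1$ on $\frac12B$. As $u$ is positive and locally Lipschitz, we may test \eqref{sub} with $\chi^2u^{2\lambda-1}$. We have
\begin{equation*}
\begin{split}
\langle du,d(\chi^2u^{2\lambda-1})\rangle&=\frac{2\lambda-1}{\lambda^2}\chi^2|df|^2+\frac2\lambda\chi f\langle df,d\chi\rangle\\
&\geq(1-\eps)|d(\chi f)|^2-Cf^2|d\chi|^2.
\end{split}
\end{equation*}
By H\"older's inequality and \eqref{mass}, it follows that
\begin{equation*}
(1-\eps)^2Y\|\chi f\|_q^2\leq c_n\int u^{q-2}(\chi f)^2+C\int_Bf^2\leq(1-\ka)^{2/n}Y\|\chi f\|_q^2+C.
\end{equation*}
So $u$ is bounded in $L^{\lambda q}(\frac12B)$, and the potential $u^{q-2}$ in \eqref{sub} is bounded in $L^{\lambda n/2}(\frac12B)$. Since $\lambda>1$, the De Giorgi--Moser estimate for subsolutions \cite[Theorem 4.1]{HL} gives $u(y)\leq C$. But $u(y)\geq(2/x)^s$ by Lemma \ref{dist}. Hence $x$ is bounded below, which proves the first estimate.

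For the second it suffices to show that $\nabla^jW(z_i)\to0$ along any sequence of pointed complete manifolds with $\Ric=-ng$ and $\Theta(z_i)\to1$. We use Anderson's theorem \cite[\S3]{An2}: there is $\delta_n>0$ such that, if the Ricci curvature is bounded and all balls contained in $B(z,r_0)$ have at least $1-\delta_n$ times the Euclidean volume, then the harmonic radius at $z$ is bounded below in terms of $n$, $r_0$ and the Ricci bound. The inclusion $B(z,\ell)\subset B(z',\ell+r(z,z'))$ gives $\Theta(z')\geq e^{-nr(z,z')}\Theta(z)$, so the hypothesis holds at $z_i$ with a fixed $r_0$. As the metrics are Einstein, a subsequence converges smoothly on a ball of fixed radius. The limit gives equality in Bishop's inequality at the center, and so it has constant curvature $-1$.
\end{proof}

\section{Asymptotics of the metric on a collar}\label{collar}

We first write down the Einstein equations where $h=h(x)$ is positive definite. Let $\nu=x\p_x$ be the unit normal to the level sets of $x$. Their shape operator is $-I+x^2Z$. Let $\zeta=\tr Z$, and let $W_\nu$ be the trace-free endomorphism $v\mapsto W(v,\nu)\nu$. The definition of $Z$, the Riccati equation and its trace are
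\begin{equation}\label{ode}
\p_xh=2x\,hZ,\qquad\p_xZ=-xZ^2-x^{-3}W_\nu,\qquad\p_x\zeta=-x\tr Z^2.
\end{equation}
The Codazzi and Gauss equations give
\begin{equation}\label{gauss}
\operatorname{div}Z=d\zeta,\qquad DZ-(n-2)Z-\zeta I+x^2\zeta Z=\Ric(h),
\end{equation}
where the operators are those of $h(x)$ and $\Ric(h)$ is viewed as an endomorphism. By the first equation and the variation formula for the Ricci tensor,
\begin{equation*}
\p_x\Ric(h)=x\big(-\Delta_hZ+\nabla^2\zeta+\mathrm{Rm}(h)*Z\big).
\end{equation*}
Here $*$ stands for a bilinear expression with coefficients polynomial in $h$ and $h^{-1}$. We apply $D$ to the second equation in \eqref{gauss}, and write $\p$ for derivatives in $y$. The components of $Z$ then satisfy
\begin{gather}
\mcl Z=x^2F,\qquad\mcl=D^2-(n-2)D+x^2h^{ij}\p_i\p_j,\label{ell}\\
F=\nabla^2\zeta+\p h*\p Z+(\p^2h+\p h*\p h)*Z+Z*Z+Z*DZ+x^2Z*Z*Z.\notag
\end{gather}
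The only linear term in $F$ is $\nabla^2\zeta$, and by \eqref{ode} it is effectively quadratic. The boundary value $Z_0=-h_0^{-1}P$ of $Z$ is determined by $h_0$, so we are dealing with a Dirichlet problem. We set $Z'=Z-Z_0$.

We measure functions on the scale of the distance to the boundary. Let $\|f\|_{k;x,y}$ be the $C^{k,1/4}$ norm of $(x',y')\mapsto f(xx',y+xy')$ on $[\frac12,1]\times\overline{B_1}$. Given $\eps>0$, we call a point $y$ \emph{$\rho$-regular} if $h$ is positive definite on $(0,\rho]\times\overline{B(y,\rho)}$ and
\begin{equation}\label{reg}
\rho^{2+|\mu|}\|\p^\mu Z'\|_{2;x,y}\leq\eps\,(x/\rho)^{1/2},\qquad0<x\leq\rho,\quad|\mu|\leq m.
\end{equation}
Theorem \ref{main} will follow by iterating the next lemma.

\begin{lemma}\label{double}
Assume \eqref{data}. There are $\eps>0$, $\rho_0\in(0,\frac1{48}]$ and $C$, depending only on $n,m,\La$, such that the following holds. If $\rho\leq\rho_0$, $|p|\leq\frac32$ and all points of $\overline{B(p,6\rho)}$ are $\rho$-regular, then $p$ is $2\rho$-regular, and
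\begin{equation}\label{better}
\rho^{2+|\mu|}\|\p^\mu Z'\|_{2;x,p}\leq C\eps^2x/\rho,\qquad0<x\leq2\rho,\quad|\mu|\leq m.
\end{equation}
\end{lemma}

\begin{proof}
The substitution $(x,y)\mapsto(\rho x,p+\rho y)$ preserves the form of $g$ and multiplies $Z$ by $\rho^2$. So we may take $\rho=1$ and $p=0$. Let $\ka\leq\eps^2$, to be chosen after $\eps$. By \eqref{data} and Proposition \ref{small}, if $\rho_0$ is small then in the new coordinates
\begin{equation}\label{kappa}
\begin{gathered}
|\p^\mu h_0|\leq\ka\ \text{ on }B_7,\quad1\leq|\mu|\leq m+5,\\
|\nabla^jW|_g\leq\ka\ \text{ on }E((0,2]\times B_7),\quad j\leq m+3.
\end{gathered}
\end{equation}
In particular $\|Z_0\|_{C^{m+3}}\leq C\ka$. Below, $C$ depends only on $n,m,\La$. There are four steps.

\emph{Step 1: the right hand side of \eqref{ell}.} Let $[\,\cdot\,]$ be the $C^{m+2,1/4}(\overline{B_6})$ norm on a level set of $x$. By \eqref{reg}, for $x\leq1$,
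\begin{equation*}
|Z|\leq C\eps,\qquad[Z]\leq C\eps x^{-7/4},\qquad[Z^2]\leq C\sup|Z|\,[Z]\leq C\eps^2x^{-7/4}.
\end{equation*}
Since $x\cdot x^{-7/4}$ is integrable, we can integrate the first and third equations in \eqref{ode} from $x=0$. Using Gronwall's inequality for the first, we get
\begin{equation*}
[h-h_0]+[Dh]\leq C\eps,\qquad[\zeta]+[D\zeta]\leq C\eps^2.
\end{equation*}
For small $\eps$, $h$ is therefore uniformly positive definite. For $x\leq1$ and $|y|\leq5$, we have the following bounds in the norm $\|\cdot\|_{0;x,y}$:
\begin{align*}
\p^\mu h&=O(\eps),&&1\leq|\mu|\leq m+2,&\p^\mu\zeta&=O(\eps^2),&&|\mu|\leq m+2,\\
\p^\mu Z,\ \p^\mu DZ&=O(\eps),&&|\mu|\leq m,&\p^\mu Z&=O(\eps x^{-1/2}),&&|\mu|=m+1.
\end{align*}
Now apply $\p^\mu$, $|\mu|\leq m$, to $\mcl Z'=x^2(F-h^{ij}\p_i\p_jZ_0)$. Each term coming from $F$ or from the commutator $[\p^\mu,h^{ij}]\p_i\p_jZ'$ contains a derivative of $\zeta$ or at least two of the small factors above. It contains at most one derivative of $Z$ of order $m+1$, and none of higher order. Thus
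\begin{equation}\label{rhs}
\|\mcl\p^\mu Z'\|_{0;x,y}\leq C\eps^2x^{3/2},\qquad x\leq1,\quad|y|\leq5,\quad|\mu|\leq m.
\end{equation}

\emph{Step 2: smallness of $Z'$.} We claim that, if $\ka$ is small in terms of $\eps$,
\begin{equation}\label{sup}
|\p^\mu Z'|\leq\eps^2\quad\text{on }(0,1]\times B_6,\quad|\mu|\leq m.
\end{equation}
Let $\theta=\ka^{2/5}$. For $x\leq\theta$, \eqref{reg} gives $|Z|\leq C\ka^{1/5}$. On $[\theta,1]$, the Riccati equation and \eqref{kappa} give $|\p_xZ|\leq C|Z|+C\ka x^{-3}$. Hence $|Z'|\leq C(\ka^{1/5}+\ka\theta^{-2})\leq C\ka^{1/5}$ on all of $(0,1]\times B_6$. For $x\leq\eps^2$, \eqref{sup} follows from \eqref{reg}. For $x\geq\eps^2$ we have $[Z']\leq C\eps^{-3}$, and \eqref{sup} follows by interpolation when $\ka$ is small.

\emph{Step 3: improved decay.} We have $\mcl x^b=b(b-n+2)x^b$. Since $n\geq3$, this gives $\mcl(2x-x^{3/2})\leq-\frac34x^{3/2}$ on $(0,1]$. For $|y_0|\leq4$ let
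\begin{equation*}
w=|y-y_0|^2+A(2x-x^{3/2}).
\end{equation*}
For a large constant $A$, we have $w\geq0$ and $\mcl w\leq-x^{3/2}$ on $(0,1]\times B(y_0,1)$, and $w\geq1$ where $x=1$ or $|y-y_0|=1$. Each component $f$ of $\p^\mu Z'$ tends to zero uniformly as $x\to0$. By \eqref{rhs}, \eqref{sup} and the maximum principle, $|f|\leq C\eps^2w$. At $y=y_0$ this says that $|f(x,y_0)|\leq C\eps^2x$.

In the variables $(x',y')$ that define our norms, $\mcl$ is uniformly elliptic and its coefficients are bounded in $C^{0,1/4}$. The interior Schauder estimates and \eqref{rhs} therefore give
\begin{equation}\label{half}
\|\p^\mu Z'\|_{2;x,y}\leq C\eps^2x,\qquad x\leq\tfrac12,\quad|y|\leq3,\quad|\mu|\leq m.
\end{equation}

\emph{Step 4: extension to $x\leq2$.} Now let $[\,\cdot\,]$ be the $C^{m+2,1/4}(\overline{B_2})$ norm. At $x=\frac12$ we have $[Z]\leq C\eps^2$ and $[h]+[h^{-1}]\leq C$. Consider the largest interval $[\frac12,x_*)$, $x_*\leq2$, on which $h$ is positive definite and $[Z]\leq1$. There $[h]+[h^{-1}]\leq C$, by the first equation in \eqref{ode}.

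Let $W_j$ denote the components of $\nabla^jW$ in the coordinates $(x,y)$. By \eqref{kappa}, $|W_j|\leq C\ka$ for $j\leq m+3$. A coordinate derivative of $W_j$ has the form $W_{j+1}+\Gamma*W_j$, where the Christoffel symbols $\Gamma$ of $g$ are polynomials in $x^{\pm1}$, $h^{\pm1}$, $\p h$ and $Z$. It follows that $[W_\nu]\leq C\ka$. The Riccati equation and Gronwall's inequality then give $[Z]\leq C\eps^2$. So for small $\eps$, $x_*=2$ and these bounds hold on $[\frac12,2]$.

The Riccati equation also gives $[\p_xZ]\leq C\eps^2$. Differentiating it in $x$, with the same rule for the derivatives of $W_j$, we find that $\p_x^2Z$ and $\p_x^3Z$ are $O(\eps^2)$ in $C^{m+1}(\overline{B_2})$ and $C^m(\overline{B_2})$ respectively. Together with \eqref{half}, this proves \eqref{better}. Finally, we fix $\eps$ so small that $2^{m+2}C\eps^2x\leq\eps(x/2)^{1/2}$ for $x\leq2$. Then $0$ is $2$-regular.
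\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{inf}, $\|\p^\mu Z'\|_{2;x,y}\leq C_gx$ for small $x$ and $|y|\leq\frac32$, with a constant that depends on $g$. So all points of $\overline{B_{3/2}}$ are $\rho$-regular for $\rho=2^{-k}\rho_0$, if $k$ is large. Each application of Lemma \ref{double} doubles $\rho$ and reduces the radius of the ball by $6\rho$. The total loss up to and including the application with $\rho=\rho_0$ is at most $12\rho_0\leq\frac14$, whatever $k$ is. By \eqref{better},
\begin{equation}\label{final}
\|\p^\mu Z'\|_{2;x,y}\leq Cx,\qquad x\leq\rho_0,\quad|y|\leq\tfrac54,\quad|\mu|\leq m,
\end{equation}
and $h$ is positive definite there. Since $D(h-h_0+x^2P)=2x^2(hZ-h_0Z_0)$, we obtain \eqref{est}. It bounds the derivatives of $\bar g$ up to order three, and so, for $x_0$ small, the curvature of $\bar g$.

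Next we prove injectivity. Choose $x_0<\rho_0$ so that $x^2|Z|\leq\frac12$ on $(0,x_0]\times B_{5/4}$, and so that the $\bar g$-distance there from $\{|y|\leq1\}$ to $\{|y|=\frac54\}$ exceeds $7x_0$. On this set $E$ is a local isometry. Suppose that $E(w_1)=E(w_2)=z$, with $w_1,w_2\in(0,x_0]\times B_1$. Two closed hemispheres always meet, so there is a unit vector at $z$ whose lifts to $w_1$ and to $w_2$ both satisfy $dx\leq0$. Consider the geodesics from $w_1$ and $w_2$ with these initial vectors. Along them $x$ is non-increasing. By \eqref{short} they stay over $B_{5/4}$ and converge to points of $\{x=0\}$. So they eventually lie in $\mcu$, where $E$ is injective. They have the same image under $E$, hence they eventually coincide, and therefore $w_1=w_2$.

It remains to bound $h_n$. Let $b=\frac12+2i<n-2$. Suppose that $Z$ is an even polynomial in $x$ plus a remainder which, together with its $D$ derivative, is $O(x^b)$. Here the coefficients and the remainder are bounded uniformly in $C^{m-2i}(B_1)$. For $i=0$ this is true by \eqref{final}. By \eqref{ode}, $h$ and $\zeta$ have expansions of the same kind, and so \eqref{ell} gives
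\begin{equation*}
(D-n+2)DZ=x^2\Pi+O(x^{b+2})\quad\text{in }C^{m-2i-2}(B_1),
\end{equation*}
where $\Pi$ is an even polynomial of degree less than $b$ with bounded coefficients. We solve this ordinary differential equation for $DZ$, whose value at $x_0$ is bounded. If $b+2<n-2$, we integrate the remainder from $x_0$ and recover the hypothesis for $i+1$. If $b+2>n-2$, we integrate it from $0$. Then $Z$ is the sum of an even polynomial, multiples of $x^{n-2}\log x$ and $x^{n-2}$, and a remainder $O(x^{b+2})$, all with uniform bounds. This happens after a loss of fewer than $n$ derivatives, and the first equation in \eqref{ode} then bounds $h_n$ in $C^{m-n}(B_1)$.
\end{proof}

The injectivity argument applies equally when $w_1$ and $w_2$ lie over two different coordinate balls satisfying \eqref{data}.

\section{Compactness of fillings}\label{compact}

We will use the following facts about a sequence of complete pointed manifolds of dimension $n+1$ with $\Ric=-ng$, whose unit balls about the base points have volume bounded below. A subsequence converges in the pointed Gromov--Hausdorff sense. Outside a closed set, the limit is a smooth Einstein manifold and the convergence is smooth \cite{CC}. This closed set has Hausdorff dimension at most $n-3$ \cite{CN}. If $n=3$, the curvature is bounded in $L^2$ on balls of fixed radius about the base points \cite{CN}, and consequently the limit is an orbifold with isolated singular points \cite{An1,BKN}.

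\begin{proof}[Proof of Theorem \ref{cpt}]
Cover $M$ by the balls $B_1$ of finitely many charts in which all the $h_0^{(j)}$ satisfy \eqref{data}, with $m=3$ and the same $\La$. By Theorem \ref{main} and the remark after its proof, there is $x_0>0$ such that $E_j$ embeds $(0,2x_0)\times M$ and the metrics $x^2g_j$ are bounded in $C^{2,1}([0,x_0]\times M)$. The first statement follows from the Arzel\`a--Ascoli theorem.

Suppose now that $h_0$ has positive scalar curvature, so that $J\geq J_0>0$ for $h_0^{(j)}$ when $j$ is large. Along each normal geodesic, up to its first focal point, \eqref{ode} gives
\begin{equation*}
\p_x\zeta\leq-\frac xn\zeta^2,\qquad\zeta|_{x=0}\leq-J_0.
\end{equation*}
So there is a focal point at some $x\leq\sqrt{2n/J_0}$. Let $\Sigma_j=E_j(\{x_0\}\times M)$. A point outside the collar is joined to $\Sigma_j$ by a minimizing normal geodesic, which has no focal point in its interior. Its distance to $\Sigma_j$ is therefore at most $\log(\sqrt{2n/J_0}/x_0)$. The complement of the collar is connected, and the components of $\Sigma_j$ have bounded diameter and are fixed in number. Hence the complement has bounded diameter.

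We take base points on $\Sigma_j$. By Proposition \ref{small}, after decreasing $x_0$, we have $\Theta\geq\frac12$ at these points, so the unit balls about them have volume at least $\frac12V(1)$. The facts recalled above now apply. The collars converge with bounded curvature, so the singular set lies in the compact part of the limit. When $n=3$, the integral of $|W|^2$ is conformally invariant. It is bounded on the collar because $x^2g_j$ has bounded curvature, and on the complement by \cite{CN}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} D. R. Adams and L. I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.
\bibitem{An1} M. T. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. 2 (1989).
\bibitem{An2} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
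\bibitem{An3} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. 18 (2008).
\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
\bibitem{Bi} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein I}, Invent. Math. 192 (2013).
\bibitem{BK} H. Brezis and T. Kato, \emph{Remarks on the Schr\"odinger operator with singular complex potentials}, J. Math. Pures Appl. 58 (1979).
\bibitem{CG1} S.-Y. A. Chang and Y. Ge, \emph{Compactness of conformally compact Einstein manifolds in dimension 4}, Adv. Math. 340 (2018).
\bibitem{CG2} S.-Y. A. Chang and Y. Ge, \emph{On the problem of filling by a Poincar\'e--Einstein metric in dimension 4}, preprint, 2025.
\bibitem{CGJQ} S.-Y. A. Chang, Y. Ge, X. Jin and J. Qing, \emph{Perturbation compactness and uniqueness for a class of conformally compact Einstein manifolds}, Adv. Nonlinear Stud. 24 (2024).
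\bibitem{CGQ} S.-Y. A. Chang, Y. Ge and J. Qing, \emph{Compactness of conformally compact Einstein 4-manifolds II}, Adv. Math. 373 (2020).
\bibitem{CYZ} S.-Y. A. Chang, P. Yang and R. Zhang, \emph{On the Poincar\'e--Einstein manifolds with cylindrical conformal infinity}, arXiv:2509.20325.
\bibitem{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below I}, J. Differential Geom. 46 (1997).
\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005).
\bibitem{DJ} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. 224 (2010).
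\bibitem{FG} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Princeton University Press, 2012.
\bibitem{GC} Y. Ge and S.-Y. A. Chang, \emph{A rigidity theorem on conformally compact Einstein manifolds in high dimensions}, arXiv:2601.21441.
\bibitem{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).
\bibitem{HL} Q. Han and F. Lin, \emph{Elliptic partial differential equations}, Courant Lecture Notes 1, 2nd ed., 2011.
\bibitem{LW} S. Lee and F. Wang, \emph{Rigidity of Poincar\'e--Einstein manifolds with flat Euclidean conformal infinity}, preprint, 2025.
\bibitem{LQS} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{MSV} R. Melrose, A. S\'a Barreto and A. Vasy, \emph{Analytic continuation and semiclassical resolvent estimates on asymptotically hyperbolic spaces}, Comm. Partial Differential Equations 39 (2014).
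\bibitem{Q} J. Qing, \emph{On the rigidity for conformally compact Einstein manifolds}, Int. Math. Res. Not. (2003).
\bibitem{SW} A. S\'a Barreto and Y. Wang, \emph{The scattering relation on asymptotically hyperbolic manifolds}, arXiv preprint, 2014.
\bibitem{SWu} A. S\'a Barreto and J. Wunsch, \emph{The radiation field is a Fourier integral operator}, Ann. Inst. Fourier 55 (2005).
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988).
\end{thebibliography}

\end{document}
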